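\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\sdpval}{\mathsf{sdpval}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{Nearly Tight Lower Bounds for Planted Clique\\ in All Polynomial-Size Semidefinite Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound of $\tilde\Omega(\sqrt n)$ for every polynomial-size semidefinite relaxation of the clique problem, in the model of extended formulations. For each fixed $d$, a relaxation of size $n^d$ has value at least $\sqrt n/(\log n)^{O(d)}$ on $G(n,\frac12)$ with high probability. The spectral bound shows that this is optimal up to the logarithmic factors.

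A bound of this strength was proved for the degree-4 Sum-of-Squares relaxation by Raghavendra and Schramm and by Hopkins, Kothari and Potechin. For higher degrees, Barak et al.\ proved $\sqrt n/2^{O(\sqrt{\log n})}$. We restrict their pseudo-calibrated witness to graphs of bounded treewidth. The restriction spoils positivity, and we recover it using a family of witnesses in which each member controls the error of the previous one.
\end{abstract}

\section{Introduction}

The largest clique in the random graph $G\sim G(n,\frac12)$ has about $2\log_2 n$ vertices. The \emph{planted clique problem} asks us to tell such a graph from one to which a clique of size $k$ has been added. The spectrum of the adjacency matrix does this when $k=\Omega(\sqrt n)$ \cite{AKS}, and it also certifies that a random graph has no clique of that size. No polynomial-time algorithm is known for either task when $k=o(\sqrt n)$.

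Much of the evidence that $\sqrt n$ is the true threshold concerns semidefinite programming (SDP). Feige and Krauthgamer \cite{FK} showed that a constant number of Lov\'asz--Schrijver rounds gains only a constant factor. For the stronger Sum-of-Squares (SOS) hierarchy, polynomial lower bounds were given in \cite{MPW,DM}. Raghavendra and Schramm \cite{RS} and Hopkins, Kothari and Potechin \cite{HKP} then obtained $\sqrt n/\operatorname{polylog}n$ at degree $4$. Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK} introduced pseudo-calibration and proved $\sqrt n/2^{O(\sqrt{r\log n})}$ at degree $r$; see also \cite{Pang}. Recently the logarithmic loss at degree $4$ was removed \cite{XFQT}, and the leading constant at degree $2$ was determined \cite{PX}.

Each of these results concerns a particular relaxation. They leave open whether a differently designed SDP of polynomial size could do better. Extended formulations \cite{Yan} make this question precise. For worst-case constraint satisfaction, Lee, Raghavendra and Steurer \cite{LRS} transferred SOS lower bounds to all SDPs, and Kothari and Lin \cite{KL} made the resulting bounds nearly exponential. These transfers hide a small hard instance inside a much larger one, so they do not apply to $G(n,\frac12)$. On random instances, lower bounds for general \emph{linear} programs appear in \cite{BFP,BR}.

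Our main result extends the bound of \cite{RS,HKP} from one SDP to all SDPs of polynomial size.

\begin{theorem}\label{thm:intro}
Fix $d\ge1$. Every SDP relaxation of maximum clique of size at most $n^d$ has value at least $\sqrt n/(\log n)^{O(d)}$ on $G\sim G(n,\frac12)$, with probability $1-n^{-1+o(1)}$.
\end{theorem}

The relaxation need not be symmetric or efficiently constructible. As usual for extended formulations, its feasible region is fixed in advance and the graph enters through the objective, where non-edges carry polynomially bounded penalties. The SOS relaxation imposes the non-edges as constraints, but a short argument reduces it to this form. We thus also improve the bound of \cite{BHK} at constant degree.

\begin{corollary}\label{cor:sos}
For fixed $r$, the degree-$2r$ SOS relaxation of maximum clique has value at least $\sqrt n/(\log n)^{O(r)}$ on $G(n,\frac12)$ with high probability.
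\end{corollary}

We do not remove the logarithmic factors, and our proof does not decide whether some polynomial-size SDP achieves $o(\sqrt n)$.

Theorem~\ref{thm:intro} goes beyond the range in which planted clique is hard for low-degree polynomials. At $k=\sqrt n/\operatorname{polylog}n$, the low-degree likelihood ratio is already unbounded at degree $O((\log\log n)^2)$. The proof has to use the fact that a small SDP cannot exploit the dense subgraph counts responsible for this.

We borrow several ideas. Pseudo-calibration and factoring along minimum vertex separators are from \cite{BHK}. Discarding components without roots is from \cite{JPRTX}. Writing a noisy PSD-valued function as a nearly low-degree square is from \cite{KL}. Our colored weights are homomorphism numbers, whose positivity under gluing is classical \cite{FLS}. The new steps are the truncation by treewidth, the argument that repairs it (Sections~\ref{sec:leading}--\ref{sec:positivity}), and the reduction of an arbitrary SDP to polynomials in which the graph and the solution share few vertices (Lemma~\ref{lem:trunc}).

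\subsection{Notation}
The integer $d$ is fixed and $n$ is sufficiently large. Terms $n^{o(1)}$ may depend on $d$ but on nothing else. We write $x_J=\prod_{v\in J}x_v$, $K_J$ for the complete graph on $J$, and $\tw$ for treewidth. We use three standard facts: treewidth does not increase under minors; gluing two graphs along a clique gives the larger of their treewidths; and changing the edges at $m$ vertices changes treewidth by at most $m$. Polynomials may have coefficients in a Euclidean space, and then $f^2$ means $\langle f,f\rangle$. Throughout,
\begin{equation}\label{eq:params}
t=60d,\qquad D=\lceil\log_2^3 n\rceil,\qquad c=D^{-600t},\qquad \mu=c/\sqrt n,\qquad k=\mu n/3 .
\end{equation}

\subsection{Organization}
Section~\ref{sec:overview} defines the model, explains why pseudo-calibration stops short, and describes our witnesses. Section~\ref{sec:main} proves the main result. The norm bounds that it uses are in Section~\ref{sec:norms}. Appendix~\ref{app} contains two lemmas adapted from earlier work and the proof of Corollary~\ref{cor:sos}.

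\section{Preliminaries and Proof Overview}\label{sec:overview}

\subsection{SDP Relaxations for Max Clique}

For each graph $G$ on $[n]$, choose penalties $\lambda_{uv}(G)\ge1$ on its non-edges and set
\[
\phi_G(S)=|S|-\sum_{\{u,v\}\subseteq S,\ uv\notin E(G)}\lambda_{uv}(G).
\]
Deleting an endpoint of a non-edge from $S$ never decreases $\phi_G(S)$, so $\max_S\phi_G(S)$ is the clique number. Constant penalties give the usual encoding of clique for extended formulations \cite{BFPS}.

\begin{definition}
An \emph{SDP relaxation of size $R$} consists of an affine slice $\mathcal K$ of the cone of $R\times R$ PSD matrices, a point $Z_S\in\mathcal K$ for each $S\subseteq[n]$, and an affine function $\ell_G$ for each graph $G$, such that $\ell_G(Z_S)=\phi_G(S)$. Its value is $\sdpval(G)=\sup_{Z\in\mathcal K}\ell_G(Z)$.
\end{definition}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro}]\label{thm:main}
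Let $k=\sqrt n/(\log n)^{O(d)}$ be as in \eqref{eq:params}. For $n\ge n_0(d)$, every relaxation whose size and penalties are at most $n^d$ satisfies
\[
\Pr_{G\sim G(n,1/2)}\bigl[\sdpval(G)\le k\bigr]<4/k^2 .
\]
\end{theorem}

A relaxation of size $O(n^2)$ achieves $O(\sqrt n)$. Take entrywise nonnegative $X$ with diagonal $x$ and $X\succeq xx^\top$. If $s=\sum_v x_v$ and $A$ is the $\pm1$ adjacency matrix, then the penalty is nonnegative and at least $s(s-1-\|A\|)/4$. The value is therefore at most $\|A\|+5$.

\subsection{The Pseudo-Calibrated Witness}

We generate the graph from a sparser one, to leave room for noise. Let $\Gamma=\mathbb F_2^2$, and give each pair of vertices an independent uniform value $g_{uv}\in\Gamma$. Let $x\in\{0,1\}^n$ have independent coordinates of mean $\mu$. Form $G$ by making each pair with $g_{uv}\ne0$ a non-edge with probability $2/3$, and making all other pairs edges. Then $G\sim G(n,\frac12)$. Form $S$ by keeping each $v$ with $x_v=1$ with probability $2/3$. We write $T$ for conditional expectation given $(g,x)$.

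A \emph{pattern} $F$ assigns an element of $\Gamma$ to each pair of vertices. We regard it as the graph of its nonzero pairs, with $|F|$ edges and with set of non-isolated vertices $V(F)$. The characters $\chi_F(g)=\prod_{uv}(-1)^{\langle F_{uv},g_{uv}\rangle}$ are orthonormal, and $\chi_F\chi_{F'}=\chi_{F+F'}$.

If we plant a clique by setting $g=0$ inside the support of $x$, then $\chi_Fx_J$ has expectation $\mu^{|V(F)\cup J|}$. We call the elements of $J$ \emph{roots}. Pseudo-calibration keeps these values for small $F$ and replaces the others by zero. This defines a linear functional on functions of $(g,x)$.

A small SDP with value at most $k$ expresses $k-\phi_G(S)$ as a sum of squares of a restricted kind. To rule this out, we want a functional that is negative on $k-\phi_G(S)$, nearly nonnegative on such squares, and of small norm.

\subsection{Problematic Patterns}

The squared norm of the functional is governed by $\sum_F\mu^{2|V(F)|}$. Patterns on $v$ vertices contribute about $c^{2v}4^{\binom v2}/v!$, which blows up once $v\gg\log(1/c)$. On the other hand, cutting off at $v$ vertices causes an error of about $c^v$, and we need this to be $n^{-\Omega(d)}$. The two requirements force $\log(1/c)\ge\Omega(\sqrt{d\log n})$. This is the loss in \cite{BHK}.

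The blow-up comes from dense patterns, so we discard patterns of large treewidth. This makes the norm small. It also preserves positivity to leading order, because treewidth behaves well when two graphs are glued along a set that is joined by disjoint paths to the roots on both sides. Other gluings give error terms. These carry a factor $n^{-1/4}$, but they multiply certain sums of coefficients, which we call \emph{marginals}, that can be as large as $n^{\Theta(d)}$. The leading term controls only one linear combination of the marginals, so it cannot absorb the errors.

\subsection{The Corrected Witness}

To control each marginal separately, we plant further vertices, which are not in the clique and have prescribed adjacencies.

\begin{definition}\label{def:template}
A \emph{template} $\cT$ consists of:
\begin{itemize}
\item an integer $w$, its \emph{width};
\item a finite set of colors, divided into \emph{clique colors} and \emph{ghost colors}, with weights $r_i\ge0$ such that the weights of the clique colors sum to $1$;
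\item a distribution $\nu_{ij}$ on $\Gamma$ for each unordered pair of (possibly equal) colors, which is the point mass at $0$ if both are clique colors.
\end{itemize}
Its \emph{weight} is $\rho=\sum_i r_i$. It is \emph{admissible} if $16t\le w\le80t^2$ and $\rho\le D^{540t}$.
\end{definition}

\begin{definition}\label{def:witness}
The pair $(F,J)$ is \emph{allowed} if
(i) every component of $F$ on $V(F)$ contains a root,
(ii) $\tw(F\cup K_{J\cap V(F)})\le w$, and
(iii) $|V(F)\setminus J|\le2D$.
For an allowed pair, put
\[
W(F,J)=\sum_\kappa\ \prod_{v\in V(F)\cup J}r_{\kappa(v)}\prod_{uv\in F}\widehat\nu_{\kappa(u)\kappa(v)}(F_{uv}).
\]
Here $\kappa$ ranges over the colorings of $V(F)\cup J$ that give clique colors to the roots, and $\widehat\nu(b)=\E_{z\sim\nu}(-1)^{\langle b,z\rangle}$. For other pairs put $W(F,J)=0$. The \emph{witness} of $\cT$ is the linear functional
\[
\pE_\cT[\chi_Fx_J]=\mu^{|V(F)\cup J|}\,W(F,J).
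\]
\end{definition}

All templates below are admissible, and we often drop the subscript. We use the following properties without comment. The number $W(F,J)$ is invariant under renaming vertices and ignores isolated roots. It satisfies $|W(F,J)|\le\rho^{|V(F)\setminus J|}$. If it is nonzero, then $F$ is \emph{thin}, meaning that $\tw(F)\le w$ and $|V(F)|\le3D$. Finally, adding isolated roots to the clique in (ii) does not affect (ii), provided the clique has at most $w+1$ vertices afterwards. Consequently:
\begin{equation}\label{eq:inv}
\parbox{0.85\textwidth}{If $F$ and $F'$ differ only on pairs of roots, and at most $w+1$ roots lie in $V(F)\cup V(F')$, then $W(F,J)=W(F',J)$.}
\end{equation}

Every witness behaves like a large clique.

\begin{proposition}\label{prop:constraints}
Let $a$ and $a_{uv}$ be functions of $g$, where $a_{uv}$ vanishes whenever $g_{uv}=0$. Then
\[
\pE[a]=\E a,\qquad \Bigl|\pE\Bigl[a\sum_v x_v\Bigr]-\mu n\,\E a\Bigr|\le\|a\|_2,\qquad \pE[a_{uv}x_ux_v]=0 .
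\]
\end{proposition}

\begin{proof}
The first identity follows from (i). The difference in the second is at most
\[
\sum_{F\ne0\text{ thin}}|\widehat a(F)|\,|V(F)|\,(\rho\mu)^{|V(F)|},
\]
which is at most $\|a\|_2$ by Cauchy--Schwarz and \eqref{eq:norm} below. For the third, $\pE[\chi_Fx_ux_v]$ does not depend on $F_{uv}$, by \eqref{eq:inv}. The four coefficients $\widehat{a_{uv}}(F)$ obtained by varying $F_{uv}$ sum to zero.
\end{proof}

We next describe the squares that we have to handle.

\begin{definition}
A \emph{state} is a pair $\alpha=(H,I)$ consisting of a pattern and a set of roots. Put $U(\alpha)=V(H)\cup I$. A root is \emph{active} if it lies in $V(H)$, and is a \emph{spectator} otherwise. Let
\[
e_\alpha=\mu^{-|I|/2}\chi_H\prod_{v\text{ active}}x_v\prod_{v\text{ spectator}}(x_v-\mu).
\]
The state is \emph{good} if $|U(\alpha)|\le D$ and it has at most $t$ active roots. A \emph{good polynomial} is a sum $f=\sum_\alpha f(\alpha)e_\alpha$ over good states, and $\|f\|^2=\sum_\alpha\|f(\alpha)\|^2$.
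\end{definition}

The main theorem follows from the next two statements.

\begin{proposition}\label{prop:reduce}
Let $A(G)$ and $B(S)$ be $R\times R$ matrices with $0\preceq A,B\preceq \mathrm{Id}$ and $R\le n^{d+1}$. There is a good polynomial $f$ with $\|f\|^2\le4R$ such that, for every admissible template,
\[
\bigl|\pE[\langle TA,TB\rangle]-\pE[f^2]\bigr|\le n^{-2d-5}.
\]
\end{proposition}

\begin{theorem}\label{thm:positive}
For every good polynomial $f$ there is an admissible template $\cT$ with $\pE_\cT[f^2]\ge-n^{-t}\|f\|^2$.
\end{theorem}

To prove Theorem~\ref{thm:positive}, we suppose that all witnesses are negative on $f^2$. Then each leading term is smaller than its error term. By varying the template, we deduce that every marginal of width $w$ is polynomially smaller than some marginal of width $w+2t$. After $O(d)$ such steps the marginals are negligible, and hence so is the error. Each step costs a polylogarithmic factor in $c$.

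\section{Proof of the Main Result}\label{sec:main}

\subsection{From an SDP to a Good Polynomial}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Let $L=\lceil7d\log_2n\rceil$ and $\eta=\ln(3/2)/(2L)$. Apply Lemma~\ref{lem:smooth} to the indicators $\mathbf 1[g_{uv}\ne0]$ and to $x$. It gives
\[
TA=\Psi\Psi^\top+4^{-L}A',\qquad TB=\psi\psi^\top+4^{-L}B',\qquad 0\preceq A',B'\preceq\mathrm{Id}.
\]
Let $y_v=(x_v-\mu)/\sqrt{\mu(1-\mu)}$. Expand $\Psi$ in the $\chi_H$ and $\psi$ in the $y_K$, and let $a_H$ and $b_K$ be the Frobenius norms of the coefficients. The lemma also gives
\begin{equation}\label{eq:tails}
\sum_He^{2\eta|H|}a_H^2\le2R,\qquad\sum_Ke^{2\eta|K|}b_K^2\le2R .
\end{equation}
Put $f_0=\Psi^\top\psi$, so that $f_0^2=\langle\Psi\Psi^\top,\psi\psi^\top\rangle\le R$ pointwise. The difference $\langle TA,TB\rangle-f_0^2$ is $4^{-L}$ times a sum of $2R^2$ products $a(g)b(x)$ with $|a|,|b|\le1$. By Lemma~\ref{lem:weak}, its pseudoexpectation is at most $4R^24^{-L}\le n^{-2d-6}$ in absolute value.

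Let $f$ consist of the terms $\chi_Hy_K$ of $f_0$ with
\begin{equation}\label{eq:keep}
|H|\le D/3,\qquad|K|\le D/3,\qquad|K\cap V(H)|\le t .
\end{equation}
Lemma~\ref{lem:trunc} gives $|\pE[f_0^2]-\pE[f^2]|=O(R^2n^{-t/5})=O(n^{-2d-6})$.

Rewriting each $y_v$ with $v\in V(H)$ in terms of $1$ and $x_v/\sqrt\mu$ shows that $f$ is good. For each $H$ this change of basis has norm at most $(1+2\sqrt\mu)^{D}(1-\mu)^{-D/2}\le2$. Hence $\|f\|^2\le4R$.
\end{proof}

\subsection{Gluing Two States}

Let $\alpha=(H,I)$ and $\beta=(H',I')$ be states, and let $Y'\subseteq U(\alpha)\cap U(\beta)$. Give the vertices of $\beta$ outside $Y'$ new names. The resulting pair $(F,J)=(H+H',I\cup I')$ is the \emph{gluing along $Y'$}. Define
\[
[\alpha,\beta]_{Y'}=\mu^{|V(F)\cup J|-(|I|+|I'|)/2}\,W(F,J).
\]

\begin{lemma}\label{lem:mobius}
We have
\[
\pE[e_\alpha e_\beta]=\sum_Y\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}[\alpha,\beta]_{Y'},
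\]
where $Y$ ranges over the subsets of $U(\alpha)\cap U(\beta)$ that contain all spectators of both states. If some spectators are given the factor $x_v$ in place of $x_v-\mu$, the same formula holds, except that $Y$ is required to contain only the remaining spectators.
\end{lemma}

\begin{proof}
If all spectators have the factor $x_v$, the left side is $[\alpha,\beta]_{U(\alpha)\cap U(\beta)}$ and the formula is M\"obius inversion. When a spectator $v$ is not glued, it stays an isolated root and contributes exactly what the constant $\mu$ would contribute in place of $x_v$. So replacing $x_v$ by $\mu$ for a set of spectators gives the sum over those $Y$ that avoid this set. Inclusion--exclusion finishes the proof.
\end{proof}

A \emph{configuration} is a tuple $(\alpha,\beta,Y,Y')$ occurring in Lemma~\ref{lem:mobius}, with $\alpha$ and $\beta$ good. Put $X=U(\alpha)\setminus Y$ and $X'=U(\beta)\setminus Y$. Call $v\in Y'$ \emph{idle} if $v\in I\cap I'$ or $v\notin V(F)\cup J$. Let $Z$ be the set of vertices of $Y$ that are not idle, and let
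\[
q=\bigl(|Z\setminus I|-|X\cap I|\bigr)+\bigl(|Z\setminus I'|-|X'\cap I'|\bigr)+2|Y\setminus Y'|.
\]
Counting the contribution of each vertex gives
\begin{equation}\label{eq:exponent}
|V(F)\cup J|-\tfrac12(|I|+|I'|)=|X|+|X'|+q/2 .
\end{equation}
Roots in $X$ or $X'$ are active, so $|Z|\le q+2t$. Also $|V(F)\setminus J|\le|X|+|X'|+2|Z|$. We define the \emph{mass} of the configuration as
\[
\mu^{|X|+|X'|+q/2}\,\rho^{|X|+|X'|+2|Z|}.
\]
Lemma~\ref{lem:schur} shows that the masses of configurations with $q\ge q_0$ and bounded $\tw(F)$ form a matrix of norm at most $\mu^{q_0/2}n^{o(1)}$.

Call a state \emph{clean} if no edge joins two of its roots. Call a good polynomial clean if all its states are clean.

\begin{lemma}\label{lem:clean}
For every good $f$ with $\|f\|=1$ there is a clean good $\bar f$ with $\|\bar f\|\le n^t$ such that $|\pE[f^2]-\pE[\bar f^2]|\le n^{-2t+o(1)}$ for all admissible templates.
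\end{lemma}

\begin{proof}
In each $e_\alpha$, erase from $\chi_H$ the edges between roots, and call the resulting polynomial $\bar f$. For roots that become isolated, write $x_v=(x_v-\mu)+\mu$. Each state then produces at most $2^t$ clean good states, with coefficients at most $1$. Each of those comes from at most $(n+1)^t4^{t^2}$ states. So $\|\bar f\|\le n^t$.

Expand $\pE[\langle f-\bar f,f+\bar f\rangle]$ by Lemma~\ref{lem:mobius}, pairing each $e_\alpha$ of $f$ with its erased version. The two versions have the same sets $Y,Y'$ and the same powers of $\mu$. A root that is non-isolated in either gluing is active in $\alpha$, or active in $\beta$, or in $Z$. By \eqref{eq:inv}, the two terms cancel unless $|Z|\ge w-2t$, and in that case $q\ge w-4t\ge12t$. If either term is nonzero, then $\tw(F)\le w+t$. Lemma~\ref{lem:schur} bounds the total by $\mu^{6t}n^{o(1)}\|f+\bar f\|\le n^{-2t+o(1)}$.
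\end{proof}

\subsection{The Leading Term}\label{sec:leading}

In this subsection and the next, $f$ is a clean good polynomial and $\gamma=(H_\gamma,I_\gamma)$ ranges over clean states.

A \emph{shape} is a pattern $\sigma$ on a vertex set $[v]$ with no isolated vertices, together with a set $I_\sigma$ of \emph{roots} and a set $O_\sigma$ of \emph{outputs}. We require that $0\le v\le D$, that $|I_\sigma|\le t$, and that $\sigma$ contain $|O_\sigma|$ vertex-disjoint paths from $I_\sigma$ to $O_\sigma$. A single vertex counts as a path. The \emph{interior} is $[v]\setminus O_\sigma$. Every edge of these paths has an endpoint in the interior. We write $v_\sigma=v$, and $h_\sigma=v-|I_\sigma|$ for the number of non-roots.

Let $s:O_\sigma\to I_\gamma$ be injective. A \emph{placement} is an injective extension $\varphi:[v]\to[n]$ of $s$ that sends the interior outside $U(\gamma)$. It defines the state
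\[
\varphi(\sigma)\circ\gamma=\bigl(H_\gamma+\varphi(\sigma),\ (I_\gamma\setminus\varphi(O_\sigma))\cup\varphi(I_\sigma)\bigr).
\]
The \emph{marginal} of $f$ along $\sigma$ is
\[
m_\sigma(\gamma,s)=\mu^{v-(|I_\sigma|+|O_\sigma|)/2}\sum_\varphi f(\varphi(\sigma)\circ\gamma),\qquad\|m_\sigma\|^2=\sum_{\gamma,s}\|m_\sigma(\gamma,s)\|^2 .
\]
Let $\cS_w$ be the set of shapes in which every component contains a root and $\tw(\sigma\cup K_{I_\sigma\cup O_\sigma})\le w$. Define
\[
\Lambda(w,\rho)=\max_{\sigma\in\cS_w}\ \rho^{h_\sigma}D^{7(v_\sigma+h_\sigma)}\|m_\sigma\| .
\]

There are at most $n^{v-|O_\sigma|}$ placements for each $(\gamma,s)$, and each good state arises from at most $D^v$ triples $(\gamma,s,\varphi)$. Cauchy--Schwarz therefore gives $\|m_\sigma\|\le c^{v-t}\mu^{-t/2}D^{v/2}\|f\|$. By \eqref{eq:params},
\begin{equation}\label{eq:apriori}
\Lambda(w,\rho)\le n^t\|f\|\qquad\text{whenever }1\le\rho\le D^{540t}.
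\end{equation}

For a state $\alpha=(H,I)$ and $N\subseteq U(\alpha)$, let $\partial N$ be the set of neighbors of $N$ outside $N$. Put
\[
\Sigma_\alpha(N)=(I\cup\partial N)\setminus N .
\]
A clean state $\gamma$ is \emph{$Y$-reduced} if $Y\subseteq U(\gamma)$ and $|\Sigma_\gamma(N)|>|I_\gamma|$ for every nonempty $N\subseteq U(\gamma)\setminus Y$. Taking $N$ to be a single spectator shows that all spectators of such a state lie in $Y$.

\begin{lemma}\label{lem:decompose}
Let $\alpha$ be clean and good, and let $Y\subseteq U(\alpha)$ contain its spectators. Then $\alpha=\varphi(\sigma)\circ\gamma$ for a unique $Y$-reduced $\gamma$ and exactly $v_\sigma!$ pairs $(\sigma,\varphi)$, which are relabelings of each other. The state $\gamma$ is good. Conversely, if $\gamma$ is $Y$-reduced, then $Y$ is contained in $U(\varphi(\sigma)\circ\gamma)$ and contains the spectators of that state.
\end{lemma}

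\begin{proof}
The function $b(N)=|\Sigma_\alpha(N)|=|I\cup N\cup\partial N|-|N|$ is submodular. So it has a unique largest minimizer among the subsets of $U(\alpha)\setminus Y$. By submodularity, $N$ is this minimizer exactly when
\[
\text{(a) } b(N')\ge b(N)\text{ for all }N'\subseteq N,\qquad\text{(b) } b(N')>b(N)\text{ for all }N\subsetneq N'\subseteq U(\alpha)\setminus Y .
\]

Given $N$, let $H_N$ be the part of $H$ inside $N\cup\Sigma_\alpha(N)$. Give it the roots $I\cap V(H_N)$ and the outputs $V(H_N)\setminus N$, and let $\gamma=(H-H_N,\Sigma_\alpha(N))$. Then $\gamma$ is clean and $U(\gamma)=U(\alpha)\setminus N$. Every expression $\alpha=\varphi(\sigma)\circ\gamma$ with $\gamma$ clean and $Y\subseteq U(\gamma)$ has this form, with $N$ the image of the interior.

Condition (a) says that no set smaller than the set of outputs separates the roots from the outputs in $H_N$. By Menger's theorem, it holds exactly when $H_N$ is a copy of a shape. Since $\Sigma_\alpha(N\cup N')=\Sigma_\gamma(N')$ for $N'$ disjoint from $N$, condition (b) holds exactly when $\gamma$ is $Y$-reduced. This proves existence and uniqueness.

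The spectators of $\alpha$ are spectators of $\gamma$, and $|I_\gamma|\le|I|$. This shows that $\gamma$ is good, and also gives the converse.
\end{proof}

Fix a template of width $w$. Let $\kappa$ be a coloring of $I_\gamma$, and let $r(\kappa)$ be the product of the weights of its colors. For a shape $\sigma$ attached by $s$, consider the extensions of $\kappa$ to the interior of $\sigma$ under which all roots of $\varphi(\sigma)\circ\gamma$ have clique colors. Let $\tau(\sigma,s,\kappa)$ be the sum, over these extensions, of
\[
\prod_{u\text{ interior}}r_{\kappa(u)}\prod_{uu'\in\sigma}\widehat\nu_{\kappa(u)\kappa(u')}(\sigma_{uu'}).
\]
Define
\[
\xi(\gamma,\kappa)=\sum_{\sigma\in\cS_w}\sum_s\frac{\tau(\sigma,s,\kappa)}{v_\sigma!}\,m_\sigma(\gamma,s),\qquad Q_\cT=\sum_{\gamma,\kappa}r(\kappa)\,\|\xi(\gamma,\kappa)\|^2\ge0 .
\]

\begin{lemma}\label{lem:leading}
An admissible template of width $w$ and weight $\rho$ satisfies
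\[
\pE_\cT[f^2]\ge Q_\cT-n^{-1/4+o(1)}\Lambda(w+2t,\rho)^2 .
\]
\end{lemma}

\begin{proof}
Expand $\pE[f^2]$ by Lemma~\ref{lem:mobius}. For each $Y$, use Lemma~\ref{lem:decompose} to write $\alpha=\varphi(\sigma)\circ\gamma$ and $\beta=\varphi'(\sigma')\circ\gamma'$. Let $(F,J)$ be the gluing of $\alpha$ and $\beta$ along $Y'$, and let $(\bar F,\bar J)$ be that of $\gamma$ and $\gamma'$.

The two interiors are not glued, so their edges survive in $F$, and $W(F,J)$ does not depend on where they are placed. Every output is a root of its state or is adjacent to the interior. Hence $V(F)\cup J$ is the disjoint union of $V(\bar F)\cup\bar J$ and the two interiors. Summing over placements and using \eqref{eq:exponent}, we get
\begin{equation}\label{eq:expansion}
\pE[f^2]=\sum_{(\gamma,\gamma',Y,Y')}(-1)^{|Y\setminus Y'|}\mu^{|X|+|X'|+q/2}\sum_{\sigma,s,\sigma',s'}\frac{W(F,J)}{v_\sigma!\,v_{\sigma'}!}\,\langle m_\sigma(\gamma,s),m_{\sigma'}(\gamma',s')\rangle .
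\end{equation}
The outer sum is over configurations in which both states are $Y$-reduced, and $X,X',Z,q$ refer to these configurations.

Suppose that $X\ne\emptyset$. Since $\gamma$ is $Y$-reduced, $|\partial X\setminus I_\gamma|>|X\cap I_\gamma|$. No vertex of $\partial X\setminus I_\gamma$ is idle, so $|Z\setminus I_\gamma|>|X\cap I_\gamma|$. The same holds for $X'$. Thus $q\ge1$ unless $X=X'=Z=\emptyset$. In that case $\gamma=\gamma'$, because both states are clean, and $Y=Y'=U(\gamma)$.

\medskip\noindent\emph{Terms with $q\ge1$.}
Suppose that $W(F,J)\ne0$. The pattern $F$ contains all edges of $\sigma$ except possibly those between outputs, and a component of $\sigma$ without a root would be a component of $F$ without a root. So $\sigma\in\cS_{w+2t}$, and likewise $\sigma'\in\cS_{w+2t}$. Outside the interiors, $\bar F$ and $F$ differ only on pairs of outputs, so $\tw(\bar F)\le w+2t$. Moreover,
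\[
|W(F,J)|\le\rho^{h_\sigma+h_{\sigma'}+|X|+|X'|+2|Z|}.
\]
Put $M(\gamma)=\sum_{\sigma\in\cS_{w+2t}}\sum_s\rho^{h_\sigma}\|m_\sigma(\gamma,s)\|$. By Lemma~\ref{lem:count},
\[
\|M\|_2\le D^t\Lambda(w+2t,\rho)\sum_{v\ge0}(4D^3)^vD^{-7v}\le2D^t\Lambda(w+2t,\rho).
\]
By Lemma~\ref{lem:schur}, these terms contribute at most $\mu^{1/2}n^{o(1)}\|M\|_2^2$ in absolute value. This is the stated error.

\medskip\noindent\emph{Terms with $q=0$.}
Here $H_\gamma$ cancels, and $F$ is the sum of the two shapes, whose outputs lie in $I_\gamma$. We claim that $(F,J)$ is allowed if and only if $\sigma,\sigma'\in\cS_w$.

Condition (iii) holds because $\alpha$ and $\beta$ are good. Each output is joined to a root by a path whose edges survive in $F$. So (i) holds exactly when every component of each shape contains a root.

For (ii), let $O$ be the union of the two sets of outputs. Let $P$ consist of the roots of $\sigma$ and the vertices of $O$ that are not outputs of $\sigma$. Define $P'$ in the same way from $\sigma'$. Then
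\[
J\cap V(F)\subseteq P\cup P'\subseteq J,\qquad|P\cup P'\cup O|\le4t .
\]
So (ii) is equivalent to $\tw(F\cup K_{P\cup P'})\le w$. This graph is contained in the clique-sum of $K_{P\cup P'\cup O}$ with $\sigma\cup K_{I_\sigma\cup O_\sigma}$ and $\sigma'\cup K_{I_{\sigma'}\cup O_{\sigma'}}$, which gives one direction. For the other, there are disjoint paths from $P'$ to all of $O$ that avoid the interior of $\sigma$. Contracting them exhibits $\sigma\cup K_{I_\sigma\cup O_\sigma}$ as a minor. The same argument applies to $\sigma'$, and the claim follows.

Now $W(F,J)$ is a weighted sum over colorings of $\E\chi_F(z)$, where the $z_{uv}\sim\nu_{\kappa(u)\kappa(v)}$ are independent. Fix the coloring $\kappa$ of $I_\gamma$ and the values of $z$ on the pairs inside $I_\gamma$. What remains is a product of one factor for each shape. So the terms with $q=0$ sum to
\[
\sum_{\gamma,\kappa}r(\kappa)\,\E_z\|\xi(\gamma,\kappa,z)\|^2
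\]
for certain vectors with $\E_z\xi(\gamma,\kappa,z)=\xi(\gamma,\kappa)$. By Jensen's inequality this is at least $Q_\cT$.
\end{proof}

\subsection{Bounding the Marginals}

The next lemma shows that the leading terms, taken over all templates, control every marginal.

\begin{lemma}\label{lem:extract}
Let $16t\le w\le80t^2$ and $1\le\rho\le D^{540t-18}$. Then $\Lambda(w,\rho)^2\le n^{o(1)}\sup_\cT Q_\cT$, where $\cT$ ranges over templates of width $w$ and weight at most $D^{18}\rho$.
\end{lemma}

\begin{proof}
Let $\sigma_0$ attain the maximum in $\Lambda(w,\rho)$. Write $v_0,h_0,I_0,O_0$ for its data. We may assume that $m_{\sigma_0}\ne0$. Since $f$ is clean, no edge of $\sigma_0$ joins two roots.

\medskip\noindent\emph{The templates.}
Use the colors $\{0\}\cup[v_0]$, of which $\{0\}\cup I_0$ are the clique colors. Put $r_*=3D^{16}\rho$. Let the weights vary over
\[
r_i\in[0,D^{-2}]\ \ (i\in I_0),\qquad r_i\in[0,r_*]\ \ (i\in[v_0]\setminus I_0),\qquad r_0=1-\sum_{i\in I_0}r_i .
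\]
For each edge $ij$ of $\sigma_0$, let $\nu_{ij}$ be the point mass at a value $z_{ij}\in\Gamma$. For every other pair involving a ghost color, let $\nu_{ij}$ be uniform. All these templates have weight at most $D^{18}\rho$. Let $Q$ be the supremum of $Q_\cT$ over them.

For an injection $s_0:O_0\to I_\gamma$, let $\kappa_{s_0}$ give color $i$ to $s_0(i)$ and color $0$ to the other roots of $\gamma$. These colorings are distinct, and $r(\kappa_{s_0})\ge\frac12\prod_{i\in O_0}r_i$ when $\gamma$ is good. Consider the vector $\Xi$ with coordinates
\[
\Xi(\gamma,s_0)=\E_z\Bigl[\chi_{\sigma_0}(z)\Bigl(\prod_{i\in O_0}r_i\Bigr)\xi(\gamma,\kappa_{s_0})\Bigr],
\]
where the $z_{ij}$ are independent and uniform. It satisfies $\|\Xi\|^2\le2r_*^tQ$, and it is a polynomial of degree at most $D+1$ in each of $r_1,\dots,r_{v_0}$. Let $\Xi_1$ be the coefficient of $r_1r_2\cdots r_{v_0}$.

Markov's inequality states that a polynomial $p$ of degree $m$ satisfies $|p'(0)|\le(2m^2/\ell)\max_{[0,\ell]}|p|$. Applying it in each variable gives
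\begin{equation}\label{eq:markov}
\|\Xi_1\|\le(3D^2/r_*)^{h_0}(3D^4)^t(2r_*^tQ)^{1/2}=n^{o(1)}(D^{14}\rho)^{-h_0}Q^{1/2}.
\end{equation}

\noindent\emph{The coefficient.}
Consider a colored shape $\sigma$ that survives the average over $z$. Both endpoint colors of every edge of $\sigma_0$ must occur in $\sigma$, so all of $[v_0]$ occurs. A color outside $O_0$ can occur only in the interior. The term is therefore divisible by $r_1\cdots r_{v_0}$. It contributes to $\Xi_1$ exactly when each color in $[v_0]$ occurs once, with the colors in $O_0$ on the outputs $s_0(i)$ and the others in the interior. In the contribution, $r_0$ is replaced by $1$.

Relabel such a shape so that vertex $i$ has color $i$ for $i\le v_0$. It has $j=v_\sigma-v_0$ further vertices, all of color $0$, and the factor $1/v_\sigma!$ becomes $1/j!$. The edges at its ghost vertices are exactly those of $\sigma_0$, with the same values, and its ghost vertices are not roots. Thus $h_\sigma\ge h_0$, and
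\[
e=(v_\sigma-v_0)+(h_\sigma-h_0)\ge j .
\]

If $e=0$ and $m_\sigma\ne0$, then $\sigma=\sigma_0$, since there are no edges between roots. This shape contributes $m_{\sigma_0}$.

If $e\ge1$, the choice of $\sigma_0$ gives $\|m_\sigma\|\le D^{-7e}\|m_{\sigma_0}\|$. Such a shape is determined by:
\begin{itemize}
\item the edges inside $I_0$ and the set of roots in $I_0$, with $O_t(1)$ choices;
\item for each further vertex, its edges to $I_0$ and whether it is a root or an output, with $O_t(1)$ choices each;
\item the pattern on the further vertices, with at most $D^{3j}$ choices by Lemma~\ref{lem:count}.
\end{itemize}
Summing over the positions in $I_\gamma$ of its further outputs increases the norm by a factor of at most $D^j$. So the shapes with a given $e\ge1$ contribute a vector of norm at most $D^{6e}D^{-7e}\|m_{\sigma_0}\|$. It follows that $\|\Xi_1\|\ge\frac12\|m_{\sigma_0}\|$.

Finally, $v_0\le h_0+t$, so $\Lambda(w,\rho)\le D^{7t}(D^{14}\rho)^{h_0}\|m_{\sigma_0}\|$. Combining this with \eqref{eq:markov} proves the lemma.
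\end{proof}

\subsection{Proof of Positivity}\label{sec:positivity}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Normalize $\|f\|=1$ and take $\bar f$ from Lemma~\ref{lem:clean}. It suffices to find an admissible template with $\pE_\cT[\bar f^2]\ge-n^{-2t}$. We may assume that $\pE_\cT[\bar f^2]<0$ for all admissible $\cT$.

For $1\le j\le30t$, let $\Lambda_j=\Lambda(16t+2tj,D^{18j})$, computed for $\bar f$. For $j<30t$, Lemma~\ref{lem:leading} shows that every template of width $16t+2tj$ and weight at most $D^{18(j+1)}$ has $Q_\cT\le n^{-1/4+o(1)}\Lambda_{j+1}^2$. Lemma~\ref{lem:extract} then gives
\[
\Lambda_j^2\le n^{-1/5}\Lambda_{j+1}^2 .
\]
By \eqref{eq:apriori}, $\Lambda_{30t}\le n^{2t}$. Apply Lemma~\ref{lem:leading} once more, to the template of width $16t$ with a single color. This gives
\[
\pE_\cT[\bar f^2]\ge-n^{-1/5}\Lambda_1^2\ge-n^{-6t}\Lambda_{30t}^2\ge-n^{-2t}.\qedhere
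\]
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal G=\{G:\sdpval(G)\le k\}$, and suppose that $p=\Pr[G\in\mathcal G]\ge4/k^2$. By Lemma~\ref{lem:factor}, there are matrices $0\preceq A(G),B(S)\preceq\mathrm{Id}$ of order $R\le n^{d+1}$ with
\[
n^{2d+3}\langle A(G),B(S)\rangle=\mathbf 1[G\in\mathcal G]\,(k-\phi_G(S)).
\]
Given $(g,x)$, the graph $G$ and the set $S$ are independent. Hence
\[
n^{2d+3}\langle TA,TB\rangle=a(g)\Bigl(k-\frac23\sum_vx_v\Bigr)+\sum_{u<v}a_{uv}(g)x_ux_v .
\]
Here $a(g)=\Pr[G\in\mathcal G\mid g]$, and $a_{uv}$ vanishes when $g_{uv}=0$, since $uv$ is then an edge. We have $\E a=p$, $\|a\|_2\le\sqrt p$ and $\frac23\mu n=2k$. By Proposition~\ref{prop:constraints}, every admissible template satisfies
\[
n^{2d+3}\,\pE[\langle TA,TB\rangle]\le-kp+\sqrt p\le-kp/2\le-2/k .
\]
So the polynomial $f$ of Proposition~\ref{prop:reduce} has $\pE[f^2]\le-n^{-2d-4}$ for every admissible template. But Theorem~\ref{thm:positive} provides one with $\pE[f^2]\ge-4Rn^{-60d}$, a contradiction.
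\end{proof}

\section{Norm Bounds}\label{sec:norms}

All the bounds in this section rest on one count.

\begin{lemma}\label{lem:count}
Let $w=O(t^2)$ and $v\le3D$. A given set of $v$ vertices supports at most $D^{3v}$ patterns of treewidth at most $w$.
\end{lemma}

\begin{proof}
Such a graph has an ordering and a supergraph in which the earlier neighbors of each vertex form a clique of size at most $w$. If $p$ is the last earlier neighbor of $u$, then the other earlier neighbors of $u$ are earlier neighbors of $p$. Choose the order, and then for each vertex choose $p$, the earlier neighbors, and the values in $\Gamma$. This leaves at most $v!\,(v\,2^{w+1}4^w)^v\le D^{3v}$ possibilities.
\end{proof}

In particular,
\begin{equation}\label{eq:norm}
\sum_{F\ne0\text{ thin}}(3\rho\mu)^{2|V(F)|}\le\sum_{v\ge1}(9\rho^2c^2D^3)^v\le1 .
\end{equation}

For a function $b(x)$ and a pattern $F$, average $b$ over the coordinates outside $V(F)$. Let $b^J$ be the coefficient of $x_J$ in the result. Since $W$ ignores isolated roots,
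\begin{equation}\label{eq:local}
\pE[\chi_Fb]=\mu^{|V(F)|}\sum_{J\subseteq V(F)}W(F,J)\,b^J .
\end{equation}

\begin{lemma}\label{lem:weak}
For all functions $a(g)$ and $b(x)$, we have $|\pE[ab]|\le2\|a\|_2\|b\|_\infty$.
\end{lemma}

\begin{proof}
We have $|b^J|\le2^{|J|}\|b\|_\infty$. So \eqref{eq:local} is at most $(3\rho\mu)^{|V(F)|}\|b\|_\infty$ in absolute value, and it vanishes unless $F$ is thin. Apply Cauchy--Schwarz and \eqref{eq:norm}.
\end{proof}

\begin{lemma}\label{lem:schur}
Fix a constant $q_0\ge0$, and let $M,M'$ be nonnegative vectors indexed by good states. Summing over the configurations with $q\ge q_0$ and $\tw(F)\le w+2t$, we have
\[
\sum M(\alpha)M'(\beta)\cdot\mathrm{mass}\ \le\ \mu^{q_0/2}n^{o(1)}\|M\|_2\|M'\|_2 .
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and symmetry, it suffices to fix $\alpha$ and bound the sum of
\[
\mathrm{mass}\cdot n^{(|X|-|X'|)/2}=(\rho c)^{|X|+|X'|}\,n^{-|X'|}\,\rho^{2|Z|}\mu^{q/2}.
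\]
Write $a=|X|$, $a'=|X'|$ and $z=|Z|$. The configuration is determined by the following choices.
\begin{itemize}
\item The set $X$: at most $D^a$ choices.
\item The set $Z$, together with which of its vertices lie in $Y'$ and which in $I'$: at most $(4D)^z$ choices.
\item The sets $X'$ and $X'\cap I'$: at most $(2n)^{a'}$ choices.
\item The idle vertices that lie in $V(F)$. Each is an active root of $\alpha$ or $\beta$, so there are at most $(D+1)^{2t}$ choices.
\item The pattern $F$: at most $D^{3(a+a'+2z+2t)}$ choices, by Lemma~\ref{lem:count}.
\end{itemize}
Since $q\ge\max(q_0,z-2t)$, the sum is at most
\[
D^{O(t)}\sum_{a,a',z\ge0}(2D^4\rho c)^{a+a'}(4D^7\rho^2)^z\mu^{\max(q_0,z-2t)/2}\le\mu^{q_0/2}n^{o(1)}.\qedhere
\]
\end{proof}

The last bound is where we use that the SDP is small. The function $f_0=\Psi^\top\psi$ is a sum of only $R$ products of a function of $g$ and a function of $x$, and this prevents the two sides from sharing many vertices.

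\begin{lemma}\label{lem:trunc}
In the proof of Proposition~\ref{prop:reduce}, $|\pE[f_0^2]-\pE[f^2]|=O(R^2n^{-t/5})$.
\end{lemma}

\begin{proof}
The coefficient of $\chi_Hy_K$ in $f_0$ has norm at most $a_Hb_K$. So it suffices to bound
\begin{equation}\label{eq:bad}
\sum a_Hb_Ka_{H'}b_{K'}\,\bigl|\pE[\chi_{H+H'}y_Ky_{K'}]\bigr|,
\end{equation}
summed over all $(H',K')$ and all $(H,K)$ that violate \eqref{eq:keep}. We first bound the unrestricted sum.

\medskip\noindent\emph{Summing over $K$ and $K'$.}
Fix $H,H'$, and put $F=H+H'$ and $V=V(F)$. By \eqref{eq:local}, the pseudoexpectation vanishes unless $F$ is thin and $K\setminus V=K'\setminus V$. In that case it is at most
\[
(2\rho\mu)^{|V|}\mu^{-(|K\cap V|+|K'\cap V|)/2}.
\]
Let $\mathsf b(I)^2=\sum_{K\supseteq I}b_K^2$. Since $\|\psi(x)\|_F^2\le R$ for all $x$, Parseval's identity for the discrete derivative of $\psi$ in the coordinates $I$ gives
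\[
\mathsf b(I)\le\sqrt R\,(2\sqrt\mu)^{|I|}.
\]
Fix $I=K\cap(V\cup V(H))$ and $I'=K'\cap V$. The remaining parts of $K$ and $K'$ coincide, so the sum of $b_Kb_{K'}$ is at most $\mathsf b(I)\,\mathsf b(I'\cup(I\setminus V))$. Apply the last display to the second factor and sum over $I'$. The unrestricted sum is then at most
\begin{equation}\label{eq:step}
\sqrt R\sum_I\mathsf b(I)(6\rho\sqrt\mu)^{|I|}\sum_{\substack{H,H':\ F\text{ thin}\\ I\subseteq V(H)\cup V(H')}}a_Ha_{H'}(6\rho\mu)^{|V(F)\setminus I|}.
\end{equation}

\noindent\emph{Summing over $H$ and $H'$.}
Put $\theta=6\rho cD^3$, so that $\theta\le\eta/4$. Fix $I$ and $H$, and consider
\[
\sum_{F\text{ thin}}(6\rho\mu)^{|V(F)\setminus I|}\,n^{(|V(H)\setminus I|-|V(H+F)\setminus I|)/2}.
\]
A vertex of $V(F)$ outside $I\cup V(H)$ has at most $n$ possible positions and contributes $6\rho c/n$. A vertex of $V(F)$ in $V(H)\setminus I$ contributes at most $6\rho c$. By Lemma~\ref{lem:count}, the sum is at most
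\[
e^\theta(1+\theta)^{|V(H)|}(1+D^3)^{|I|}\le2e^{2\theta|H|}(2D^3)^{|I|}.
\]
Let $\mathsf a(I)^2=\sum_{H:\,V(H)\supseteq I}e^{2\theta|H|}a_H^2$. Split $I$ into a part $I_1\subseteq V(H)$ and a part $I_2\subseteq V(H')$, and apply Cauchy--Schwarz as in Lemma~\ref{lem:schur}. The inner sum of \eqref{eq:step} is at most
\[
2(2D^3)^{|I|}\sum_{I_1\sqcup I_2=I}\mathsf a(I_1)\,\mathsf a(I_2).
\]

\noindent\emph{Summing over $I$.}
We have $\binom mj\le\eta^{-j}e^{\eta m}$ and $|V(H)|\le2|H|$. So \eqref{eq:tails} gives
\begin{equation}\label{eq:levels}
\sum_{|I|=j}\mathsf b(I)^2\le2R\,\eta^{-j},\qquad\sum_{|I|=j}\mathsf a(I)^2\le2R\,(2/\eta)^j .
\end{equation}
By Cauchy--Schwarz, the sets $I$ of size $j$ contribute to \eqref{eq:step} at most
\[
O(R^2)\,(40\rho D^3\sqrt\mu/\eta)^j\le O(R^2)\,n^{-j/5}.
\]

We now return to \eqref{eq:bad}. If $|K\cap V(H)|>t$, then $j>t$, and these terms total $O(R^2n^{-t/5})$. For the terms with $|H|>D/3$ or $|K|>D/3$, repeat the argument with $a_H$ or $b_K$ restricted to that range. In deriving \eqref{eq:levels} we used only $3/4$ of the exponent available in \eqref{eq:tails}. So the restriction gains a factor $e^{-\eta D/12}=n^{-\omega(1)}$.
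\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKS} N. Alon, M. Krivelevich, B. Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms}, 1998.
\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
\bibitem{BFP} G. Braun, S. Fiorini, S. Pokutta. Average case polyhedral complexity of the maximum stable set problem. arXiv:1311.4001.
\bibitem{BFPS} G. Braun, S. Fiorini, S. Pokutta, D. Steurer. Approximation limits of linear programs (beyond hierarchies). FOCS 2012.
\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.}, 2015.
\bibitem{BR} J. Brown-Cohen, P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. arXiv:1911.02911.
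\bibitem{DM} Y. Deshpande, A. Montanari. Improved sum-of-squares lower bounds for hidden clique and hidden submatrix problems. COLT 2015.
\bibitem{FGPRT} H. Fawzi, J. Gouveia, P. Parrilo, R. Robinson, R. Thomas. Positive semidefinite rank. \emph{Math. Program.}, 2015.
\bibitem{FK} U. Feige, R. Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM J. Comput.}, 2003.
\bibitem{FLS} M. Freedman, L. Lov\'asz, A. Schrijver. Reflection positivity, rank connectivity, and homomorphism of graphs. \emph{J. Amer. Math. Soc.}, 2007.
\bibitem{HKP} S. Hopkins, P. Kothari, A. Potechin. SoS and planted clique: tight analysis of MPW moments at all degrees and an optimal lower bound at degree four. 2015.
\bibitem{JPRTX} C. Jones, A. Potechin, G. Rajendran, M. Tulsiani, J. Xu. Sum-of-squares lower bounds for sparse independent set. arXiv:2111.09250.
\bibitem{KL} P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
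\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
\bibitem{MPW} R. Meka, A. Potechin, A. Wigderson. Sum-of-squares lower bounds for planted clique. STOC 2015.
\bibitem{Pang} S. Pang. SOS lower bound for exact planted clique. CCC 2021.
\bibitem{PX} A. Potechin, J. Xu. Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.
\bibitem{RS} P. Raghavendra, T. Schramm. Tight lower bounds for planted clique in the degree-4 SOS program. 2015.
\bibitem{XFQT} H. Xu, S. Fu, Y. Qiao, D. Tao. Sharp norms from finite structure: graph matrices and structured chaoses. arXiv:2609.14266.
\bibitem{Yan} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.}, 1991.
\end{thebibliography}

\appendix
\section{Factorizations from Earlier Work}\label{app}

We use the following rescaling theorem (\cite{BDP}; \cite[Corollary 6.8]{FGPRT}). If a matrix with entries in $[0,\Theta]$ has a factorization $\langle A_i,B_j\rangle$ by PSD matrices of order $R$, then it has one of the same order with $\max_i\|A_i\|\cdot\max_j\|B_j\|\le R\Theta$.

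\begin{lemma}\label{lem:factor}
Consider a relaxation whose size and penalties are at most $n^d$. There are matrices $0\preceq A(G),B(S)\preceq\mathrm{Id}$ of order at most $n^{d+1}$ such that
\[
n^{2d+3}\langle A(G),B(S)\rangle=\mathbf 1[\sdpval(G)\le k]\,(k-\phi_G(S)).
\]
\end{lemma}

\begin{proof}
Pass to the smallest face of the PSD cone that contains $\mathcal K$, so that $\mathcal K$ has a positive definite point. If $\sdpval(G)\le k$, strong duality gives $C_G\succeq0$ and $c_G\ge0$ with $k-\ell_G(Z)=\langle C_G,Z\rangle+c_G$ on $\mathcal K$. Use the factors $C_G\oplus c_G$ and $Z_S\oplus1$, and use the zero matrix for all other graphs. The entries are at most $n^{d+2}$, so the rescaling theorem applies.
\end{proof}

The next lemma adapts the basic decomposition of Kothari and Lin \cite{KL} to one-sided noise.

\begin{lemma}\label{lem:smooth}
Let $z$ have independent $0/1$ coordinates. Obtain $z'$ by keeping each $1$ independently with probability $2/3$. Let $A(z')$ be an $R\times R$ matrix with $0\preceq A\preceq\mathrm{Id}$. Let $L\ge1$ be an integer and $\eta=\ln(3/2)/(2L)$. Then
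\[
\E[A\mid z]=\Psi(z)\Psi(z)^\top+4^{-L}A'(z),\qquad0\preceq A'\preceq\mathrm{Id},
\]
where the coefficients of $\Psi$ in the orthonormal product basis satisfy $\sum_Ke^{2\eta|K|}\|\widehat\Psi(K)\|_F^2\le2R$.
\end{lemma}

\begin{proof}
Split the noise into steps $z=z_0,z_1,\dots,z_L=z'$, each of which keeps a $1$ with probability $e^{-2\eta}$. Corresponding coordinates of $z_{j-1}$ and $z_j$ have correlation at most $e^{-\eta}$. Put $A_L=A$, and for $j=L,\dots,1$ define
\[
X_j=\E[A_j\mid z_{j-1}],\qquad A_{j-1}=4(X_j-X_j^2).
\]
By induction $0\preceq A_j\preceq\mathrm{Id}$. Hence $\sum_Ke^{2\eta|K|}\|\widehat X_j(K)\|_F^2\le R$, and
\[
\E[A\mid z]=\sum_{j=1}^L4^{j-L}\,\E[X_j^2\mid z]+4^{-L}A_0 .
\]

Write $z_{j-1}$ as the coordinatewise product $z\zeta$, where $\zeta$ is a random mask. Let $\Psi$ be the horizontal concatenation of the blocks $2^{j-L}\sqrt{\Pr[\zeta]}\,X_j(z\zeta)$ over all $j$ and $\zeta$.

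The inner product with weights $e^{2\eta|K|}$, averaged over $\zeta$, factors over the coordinates. Under it, the basis functions of $z_{j-1}$ remain orthogonal, and the one indexed by $K$ has squared norm at most $e^{2\eta|K|}$. So the weighted squared norm of $\Psi$ is at most $\sum_j4^{j-L}R\le2R$.
\end{proof}

\subsection{Additional Proofs}

The degree-$2r$ SOS relaxation maximizes $\sum_v\mathcal L[x_v]$ over linear functionals $\mathcal L$ on polynomials of degree at most $2r$ in Boolean variables. It requires that $\mathcal L[1]=1$, that $\mathcal L$ be nonnegative on squares, and that $\mathcal L[x_U]\in[0,1]$, with $\mathcal L[x_U]=0$ unless $U$ is a clique.

\begin{proof}[Proof of Corollary~\ref{cor:sos}]
Let $d=4r+2$. Apply Theorem~\ref{thm:main} to the degree-$4r$ SOS relaxation of the Boolean cube, with all penalties equal to $n^d$. With high probability there is a feasible $\mathcal L$ with $\mathcal L[\phi_G]\ge k$.

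Let $|U|\le2r$ and $u,v\in U$. The polynomials $x_U$, $1-x_U$ and $x_ux_v-x_U$ are idempotent, so their values under $\mathcal L$ are nonnegative. Since the total penalty is at most $n$, it follows that $0\le\mathcal L[x_U]\le n^{1-d}$ whenever $U$ is not a clique. Replace these values by zero. Let $N\le2n^r$ be the number of cliques of size at most $r$. On those cliques, the new degree-$2r$ moment matrix is $\succeq-Nn^{1-d}\,\mathrm{Id}$, and its other rows vanish.

The uniform distribution on these $N$ cliques has moment matrix $\zeta\zeta^\top/N$, where $\zeta$ is their inclusion matrix. The inverse of $\zeta$ has entries in $\{0,\pm1\}$, so this moment matrix is $\succeq N^{-3}\,\mathrm{Id}$. Since $n^{d-1}\cdot n\ge N^4n$ may be arranged by increasing $d$ to $4r+3$, the average of the two functionals is feasible. Its value is at least $k/2$.
\end{proof}

\end{document}
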